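\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tod}{\overset{d}{\to}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Disc}{Disc}

\begin{document}

\begin{center}
{\Large\textbf{Stable laws for Birkhoff sums of circle rotations with a fixed starting point}}

\vspace{5mm}

{\footnotesize \textbf{Keywords:} continued fraction, Kesten's theorem, discrepancy, bounded variation, quantum modular form}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
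\end{center}

\begin{abstract}
Let $f$ be a $1$-periodic function of bounded variation and mean zero, let $\beta$ be any real number, and let only $\alpha$ be random. We find the joint limit distribution of the last value, the maximum and the minimum of the sums $\sum_{n=1}^N f(n\alpha+\beta)$, $N \le M$. This extends a limit law of Borda for $f(x)=\{x\}-1/2$ and $\beta=0$, and shows that Kesten's Cauchy law holds for every fixed starting point. We also obtain stable limit laws for the discrepancy of the sequence $\{n\alpha\}$, and prove Borda's analogue of Zagier's continuity conjecture at every irrational.
\end{abstract}

\section{Introduction}

The aim of this paper is to describe the Birkhoff sums of a random circle rotation when nothing but the angle is random. The model case is
\[ S_N(\alpha,\beta)=\sum_{n=1}^N \psi(n\alpha+\beta), \qquad \psi(x)=\{x\}-\frac12 . \]
The sum $S_N(\alpha)=S_N(\alpha,0)$ has been studied since the work of Hardy and Littlewood, Hecke and Ostrowski in the 1920s.

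Throughout, $\mu$ is an absolutely continuous probability measure on $[0,1]$, and $\alpha\sim\mu$ means that $\alpha$ has law $\mu$. We put $\T=\R/\Z$ and $\osc=\sup-\inf$, and $\varphi$ is Euler's function. With
\[ \chi(t)=|t|+\frac{2i}{\pi}\, t\log|t|, \qquad \chi(0)=0, \]
the laws $\Stab(1,\pm1)$ have characteristic functions $e^{-\chi(\pm t)}$. The standard Cauchy law has characteristic function $e^{-|t|}$.

Kesten \cite{KE1} proved that $S_M(\alpha,\beta)/\log M$ has a Cauchy limit if $(\alpha,\beta)$ is uniform on the unit square, and that the same is true with the centered indicator of an interval in place of $\psi$. He asked whether $\beta$ can be fixed; the question is recorded as open in \cite{BO1,BO2}. Dolgopyat and Sarig \cite{DS} obtained a Cauchy limit for $\beta=0$ by randomizing the length of the sum as well. For related Cauchy laws, see Dolgopyat and Fayad \cite{DF} on toral translations, and El-Baz, Str\"ombergsson and Wu \cite{ESW} on Dedekind sums.

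For the extreme values, Borda \cite[Theorem 1]{BO1} proved that if $\alpha\sim\mu$ and $\beta=0$, then
\begin{equation}\label{vector}
\left( \frac{\max_{0\le N<M}S_N(\alpha,\beta)-E_M}{\sigma_M},\ \frac{\min_{0\le N<M}S_N(\alpha,\beta)+E_M}{\sigma_M}\right)
\end{equation}
converges in distribution to $\Stab(1,1)\otimes\Stab(1,-1)$. Here $\sigma_M=\frac{3}{8\pi}\log M$ and $E_M=\frac{3}{4\pi^2}\log M\log\log M+D_\infty\log M$ with a constant $D_\infty$. In \cite{BO2} he treated the indicator of $[0,r]$ with rational $r$, again for $\beta=0$.

Our first result covers every starting point. If $\beta$ is irrational, let $X_\beta$ be uniform on $[0,1)$. If $\beta$ is rational with denominator $m$, let $X_\beta=a/m$, $0\le a<m$, with probability proportional to $\varphi(d)/d$, where $d=\gcd(a,m)$. Put $\Theta=(2X_\beta-1)^2$.

\begin{thm}\label{betatheorem}
Let $\beta\in\R$ and $\alpha\sim\mu$. As $M\to\infty$, the vector \eqref{vector} converges in distribution to the law with characteristic function
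\[ \exp\Big(-\E\big[\chi(\Theta t_1-(1-\Theta)t_2)+\chi((1-\Theta)t_1-\Theta t_2)\big]\Big). \]
Its two coordinates are independent if and only if $2\beta\in\Z$.
\end{thm}

\noindent Borda's theorem is the case $\Theta=1$, and the asymptotic independence found there is special to two points of the circle. Our second result answers Kesten's question.

\begin{thm}\label{kestentheorem}
Let $f$ be a real $1$-periodic function of bounded variation and mean zero, let $\beta\in\R$ and $\alpha\sim\mu$. Then
\[ \frac{1}{\log M}\sum_{n=1}^M f(n\alpha+\beta)\tod \sigma\cdot\mathrm{Cauchy} \qquad\textrm{as } M\to\infty, \]
where $\sigma=\sigma(f,\beta)\ge 0$ is positive if and only if $f(x+)\ne f(x-)$ for some $x$. For $f=\psi$ we have $\sigma=\frac{3}{4\pi}\E\int_0^1|v^2-\Theta|\dd v$. This equals $\frac1{2\pi}$ for $\beta=0$, $\frac1{3\pi}$ for $\beta=\frac12$, and $\frac1{4\pi}$ for every irrational $\beta$.
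\end{thm}

Both results are special cases of Theorem \ref{maintheorem}, a joint limit law valid for all functions of bounded variation. No Diophantine condition is imposed on the starting point or on the discontinuities.

The proof expresses each quantity as a sum $\sum_k a_{k+1}W_k(Mq_k\alpha)$ plus a remainder, where $a_k$ and $q_k$ are the partial quotients and convergent denominators of $\alpha$. The remainder can be as large as the scaling factor $\log M$, but it obeys a law of large numbers. The function $W_k$ is determined by $a_1,\ldots,a_k$, whereas the phase $Mq_k\alpha$ modulo $1$ depends on much later partial quotients. A martingale argument shows that these phases can nevertheless be treated as independent uniform variables.

Section \ref{quantumsection} states our result on the continuity conjecture of \cite{BO1}, and Section \ref{limitsection} states the general limit laws. The former is proved in Section \ref{hpsection}, the latter in Sections \ref{transfersection} and \ref{proofsection}.

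\section{Quantum modular behavior}\label{quantumsection}

Let $-\infty\le p\le\infty$, $p\neq0$. For a rational $r$ with denominator $q$, put
\[ J_p(r)=\Bigg(\sum_{N=0}^{q-1}e^{pS_N(r)}\Bigg)^{1/p}, \]
interpreted as the maximum resp.\ minimum of $e^{S_N(r)}$ if $p=\infty$ resp.\ $p=-\infty$. Then $J_p$ is $1$-periodic and $J_{-p}(r)=1/J_p(-r)$. Let $Tx=\{1/x\}$, $T0=0$ be the Gauss map.

The limit law in \cite{BO1} rests on the function $h_p(r)=\log(J_p(r)/J_p(T^2r))$. By \cite[Theorem 3]{BO1}, it has a finite limit at every irrational whose partial quotients of even (if $p>0$) resp.\ odd (if $p<0$) index are unbounded. This parallels the work of Aistleitner and Borda \cite{AB} on Zagier's continuity conjecture for the figure-eight knot \cite{ZA}. Borda conjectured that the condition on the partial quotients is unnecessary. We prove this, also for the one-step function
\[ H_p(r)=\log\frac{J_p(r)}{J_p(-1/r)}, \qquad r\in(0,1)\cap\Q . \]

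\begin{thm}\label{continuitytheorem}
For every $-\infty\le p\le\infty$, $p\ne0$, both $H_p$ and $h_p$ have a finite limit at every irrational $\alpha\in(0,1)$. They therefore extend to functions on $(0,1)$ which are continuous at all irrationals.
\end{thm}

\noindent For $H_{-\infty}$ we find an explicit formula, see Lemma \ref{minlemma}. We make no claim about Zagier's original conjecture.

\section{Limit laws}\label{limitsection}

Let $f$ be a real $1$-periodic function of bounded variation and mean zero. A starting point can be absorbed into $f$, so we consider
\[ S_N^f=\sum_{n=1}^Nf(n\alpha), \qquad L_{p,M}=\frac1p\log\sum_{N=0}^{M-1}e^{pS_N^f}, \]
with $L_{\infty,M}=\max_{0\le N<M}S_N^f$ and $L_{-\infty,M}=\min_{0\le N<M}S_N^f$. When $\alpha$ is close to a fraction with denominator $q$, the shape of the sums is governed by the $1$-periodic function
\[ F_q(u)=\int_0^u\sum_{j=0}^{q-1}f\Big(\frac{v+j}{q}\Big)\dd v . \]
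Put $A_M=\sum_{q\le M}\varphi(q)q^{-2}\osc F_q$.

\begin{thm}\label{maintheorem}
(i) Choose $q\le M$ with probability proportional to $\varphi(q)/q^2$. As $M\to\infty$, $F_q$ converges in distribution in $C(\T)$ to a random function $F$. We have $F=0$ almost surely if and only if $f(x+)=f(x-)$ for all $x$.

(ii) There are constants $d_p=-d_{-p}$, depending on $f$ but unchanged by translations of $f$, with the following property. Let $E_{p,M}=\sgn(p)A_M\log\log M+d_p\log M$. If $\alpha\sim\mu$ and $-\infty\le p'<0<p\le\infty$, then
\[ \frac{1}{\log M}\left(S_M^f,\ L_{p,M}-E_{p,M},\ L_{p',M}-E_{p',M}\right) \]
converges in distribution to the law on $\R^3$ with characteristic function
\[ \exp\Big(-\frac6\pi\,\E\chi(t\cdot Y)\Big), \qquad Y=\big(\eps F(U),\ \max(\eps F),\ \min(\eps F)\big). \]
Here $\eps\in\{\pm1\}$ and $U\in\T$ are uniform, and $\eps,U,F$ are independent.
\end{thm}

\noindent This contains \cite[Theorem 8]{BO1}, the general form of Borda's limit law. By (i), $A_M/\log M\to\frac6{\pi^2}\E\osc F$. We keep the exact sum because it is multiplied by $\log\log M$. Our proof gives neither a rate of convergence nor a closed form for $d_p$.

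The following corollary was proved in \cite[Theorem 3]{BO2} for rational $r$, and the irrational case was left there as a question.

\begin{cor}\label{intervalcorollary}
Let $r\in(0,1)$ be arbitrary, $f(x)=\one_{[0,r]}(\{x\})-r$ and $\alpha\sim\mu$. With a suitable constant $c(r)$ and $E_M'=\frac1{\pi^2}\log M\log\log M-c(r)\log M$,
\[ \frac{2\pi}{\log M}\Big(\max_{0\le N<M}S_N^f-E_M',\ \min_{0\le N<M}S_N^f+E_M'\Big)\tod\Stab(1,1)\otimes\Stab(1,-1). \]
\end{cor}

The method also applies to the discrepancy
\[ \Disc_N(\alpha)=\sup_{0\le a\le b\le1}\Bigg|\sum_{n=1}^N\one_{[a,b)}(\{n\alpha\})-N(b-a)\Bigg| . \]
Kesten \cite{KE2} found its asymptotics in measure, and that of its maximum. The existence of limit laws is posed as an open problem in \cite[Section 2]{BO2}.

\begin{thm}\label{discrepancytheorem}
There are constants $c,c'$ such that for $\alpha\sim\mu$, both
\[ \frac{\Disc_M(\alpha)-\frac{2}{\pi^2}\log M\log\log M-c\log M}{\frac1\pi\log M} \]
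and
\[ \frac{\max_{0\le N<M}\Disc_N(\alpha)-\frac{3}{\pi^2}\log M\log\log M-c'\log M}{\frac3{2\pi}\log M} \]
converge in distribution to $\Stab(1,1)$.
\end{thm}

\section{The functions $H_p$ and $h_p$}\label{hpsection}

From now on $\alpha=[0;a_1,a_2,\ldots]$ is irrational with convergents $p_k/q_k$, and $q_{-1}=0$, $q_0=1$. We use the following elementary facts. If $\gcd(a,q)=1$ and $y_n=x+na/q+O(1/q)$, then
\begin{equation}\label{koksma}
\sum_{n=1}^q\psi(x+na/q)=\psi(qx), \qquad \sum_{n=1}^q|\psi(y_n)-\psi(x+na/q)|\ll1 .
\end{equation}
Indeed, all but $O(1)$ terms of the second sum are $O(1/q)$. This bound does not depend on the value given to $\psi$ at the integers.

Let $Rx=\{-1/x\}$. We recall a classical reciprocity formula. If $r=a/q\in(0,1)$ is reduced, $0\le N<q$, $m=\lfloor Nr\rfloor$ and $x=\{Nr\}$, then
\begin{equation}\label{reciprocity}
S_N(r)=S_m(Rr)+\frac{x(x+r-1)}{2r}.
\end{equation}
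To see this, count the lattice points of $[1,N]\times[1,m]$ on either side of the line through the origin with slope $r$. This gives $\sum_{n\le N}\lfloor nr\rfloor+\sum_{j\le m}\lfloor j/r\rfloor=Nm$, that is, $S_N(r)+S_m(1/r)=x(x+r-1)/(2r)$. Since $m<a$, we have $S_m(1/r)=-S_m(Rr)$.

\subsection{Finite $p$}

Fix a finite $p\ne0$; constants may depend on $p$. Call a probability measure $\nu$ on $\T$ \emph{conformal} if $\nu(E+\alpha)=\int_Ee^{p\psi(x+\alpha)}\dd\nu(x)$ for all Borel sets $E$. The uniqueness of such measures for potentials of bounded variation is known from Conze and Guivarc'h \cite{CG}; we include the short argument. For a rational $r$ with denominator $q$, define the probability measure
\[ \nu_r=J_p(r)^{-p}\sum_{N=0}^{q-1}e^{pS_N(r)}\delta_{\{Nr\}} . \]

\begin{lem}\label{conformallemma}
As $r\to\alpha$, the measures $\nu_r$ converge weakly to a measure with full support and no atoms.
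\end{lem}

\begin{proof}
Let $\nu$ be a weak limit along a sequence $r\to\alpha$. Let $\psi^*=\psi$ off $\Z$ and $\psi^*=0$ on $\Z$. Since $S_{q-1}(r)=0$,
\begin{equation}\label{discreteconformal}
\nu_r(E+r)=\int_Ee^{p\psi^*(x+r)}\dd\nu_r(x).
\end{equation}
Fix $n$. For $r$ close to $\alpha$ and $1\le k\le n$, \eqref{koksma} gives $\sum_{j=1}^{q_k}\psi^*(x+jr)=O(1)$. Hence $\nu_r(I+q_kr)\gg\nu_r(I)$ for every arc $I$. If $|I|$ and $|r-\alpha|$ are small in terms of $n$ and $\alpha$, these $n$ arcs are disjoint, so $\nu_r(I)\ll1/n$. Thus $\nu$ has no atoms. We can therefore pass to the limit in \eqref{discreteconformal}, tested against continuous functions, and $\nu$ is conformal.

Now let $\nu$ be any conformal measure, and let $I$ be an arc of length $3/q_k<1$ with midpoint $x$. The arcs $I+N\alpha$, $0\le N<q_k$, cover $\T$ with bounded multiplicity. By \eqref{koksma}, each $S_N(\alpha,\cdot)$ has oscillation $O(1)$ on $I$. Hence
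\[ 1\asymp\sum_{N<q_k}\nu(I+N\alpha)\asymp\nu(I)\sum_{N<q_k}e^{pS_N(\alpha,x)} . \]
So $\nu$ has full support, and any two conformal measures satisfy $\nu(I)\ge c\nu'(I)$ with $c=c(p)>0$. Integrating against a nonnegative continuous function of $x$ and letting $k\to\infty$ gives $\nu\ge c\nu'$.

Let $t\le1$ be maximal with $\nu\ge t\nu'$. If $t<1$, then $(\nu-t\nu')/(1-t)$ is conformal and so dominates $c\nu'$, contradicting maximality. Hence $\nu=\nu'$, and all weak limits coincide.
\end{proof}

\subsection{The minimum}

For $r\in(0,1)$ let $r_i=R^ir$, stopping when $0$ is reached. Put $\delta_{-1}=1$ and $\delta_i=r_0r_1\cdots r_i$. With $c_i=\lceil1/r_i\rceil\ge2$ we have $r_{i+1}=c_i-1/r_i$ and $\delta_{i+1}=c_i\delta_i-\delta_{i-1}$. Thus the sequence $\delta_i$ is strictly decreasing and convex. Let $i_1<i_2<\cdots$ be the indices for which $r_i\neq0$ and $\lfloor1/r_i\rfloor$ is even, and define
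\[ \Delta(r)=\delta_{i_1}-\delta_{i_2}+\delta_{i_3}-\cdots . \]
Formulas for the extreme values of $S_N$ with a bounded error go back to Schoissengeier \cite{SCH1}. We need an exact one.

\begin{lem}\label{minlemma}
For every rational $r\in(0,1)$,
\[ H_{-\infty}(r)=\frac{\Delta(r)^2-(1-r)^2}{8r}. \]
The function $\Delta$ is continuous at every irrational.
\end{lem}

\begin{proof}
Let $r$ have denominator $q$, and let $r_n=0$. Given $0\le N<q$, put $N_0=N$, $N_{i+1}=\lfloor N_ir_i\rfloor$ and $x_i=\{N_ir_i\}$. Then
\begin{equation}\label{xconditions}
x_i\in[0,1), \qquad x_i/r_i-x_{i+1}\in\Z \quad (0\le i<n), \qquad x_n=0 .
\end{equation}
Conversely, every sequence satisfying \eqref{xconditions} comes from some $N$. Indeed, start with $N_n=0$. By downward induction, $N_i=(N_{i+1}+x_i)/r_i$ is a nonnegative integer smaller than the denominator of $r_i$.

Put $y_i=2x_i+r_i-1$ for $i<n$, $y_n=0$, and $\kappa_i=y_i/r_i-y_{i+1}$. The integrality condition in \eqref{xconditions} says exactly that $\kappa_i$ is an integer with
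\begin{equation}\label{parity}
\kappa_i\equiv\lfloor1/r_i\rfloor+1\pmod2 .
\end{equation}
Further, $\delta_{i-1}y_i=\sum_{j\ge i}\kappa_j\delta_j$. Iterating \eqref{reciprocity} gives
\[ 8S_N(r)=\sum_{i<n}\frac{y_i^2-(1-r_i)^2}{r_i}. \]

Define an increasing sequence by $u_{-1}=0$, $u_0=1$, $u_{i+1}=c_iu_i-u_{i-1}$. Then $u_i\delta_{i-1}-u_{i-1}\delta_i=1$, so $\sum_{i\le j}1/(\delta_{i-1}\delta_i)=u_j/\delta_j$. As $\delta_n=0$, we obtain
\[ \begin{split} \sum_{i<n}\frac{y_i^2}{r_i}&=\sum_{i,j<n}\kappa_i\kappa_j\,u_{\min(i,j)}\delta_{\max(i,j)}\\ &=\sum_{0\le a\le b<n}(u_a-u_{a-1})(\delta_b-\delta_{b+1})(\kappa_a+\cdots+\kappa_b)^2 . \end{split} \]
Choose $\kappa_{i_1}=1$, $\kappa_{i_2}=-1$, $\kappa_{i_3}=1$ and so on, and $\kappa_i=0$ otherwise. Then every $\kappa_a+\cdots+\kappa_b$ lies in $\{0,\pm1\}$. So this choice minimizes all the squares simultaneously subject to \eqref{parity}.

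It also comes from an actual $N$. If $j\ge i$ is the first index with $\kappa_j\ne0$, then $r_j\le1/2$, and by convexity
\[ \delta_{i-1}|y_i|\le\delta_j\le\delta_{j-1}-\delta_j\le\delta_{i-1}-\delta_i . \]
If there is no such $j$, then $y_i=0$. In both cases $|y_i|\le1-r_i$, so $x_i\in[0,1)$. Since $|y_i|=\Delta(r_i)$, we conclude that
\[ 8\log J_{-\infty}(r)=\sum_{i<n}\frac{\Delta(r_i)^2-(1-r_i)^2}{r_i} . \]
Subtracting the same formula for $Rr$ proves the first claim.

At an irrational point, $r_i<1/2$ infinitely often. Otherwise $c_i=2$ eventually, and the positive numbers $\delta_i$ would eventually form a strictly decreasing arithmetic progression. Hence $\delta_i\to0$. For fixed $k$, the numbers $\lfloor1/r_i\rfloor$, $i\le k$, are constant near the point, and the $\delta_i$, $i\le k$, are continuous there. The rest of the alternating series is at most $\delta_k$ in absolute value. This proves continuity.
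\end{proof}

\subsection{Continuity at all irrationals}

\begin{proof}[Proof of Theorem \ref{continuitytheorem}]
Let $p$ be finite and $r=a/q$. For each $0\le m<a$ there is exactly one $0\le N<q$ with $\lfloor Nr\rfloor=m$ and $\{Nr\}<r$, namely $N=\lceil m/r\rceil$. So \eqref{reciprocity} gives
\[ e^{-pH_p(r)}=\int_{[0,r)}e^{-px(x+r-1)/(2r)}\dd\nu_r(x). \]
By Lemma \ref{conformallemma}, this has a finite positive limit as $r\to\alpha$.

Lemma \ref{minlemma} settles $H_{-\infty}$. For $H_\infty$, note that $R(1-1/t)=\{-1/(t-1)\}$ for $t>1$. Hence $R^{a_1}(1-r)=R(Tr)$ for $r$ near $\alpha$, and
\[ \begin{split} H_\infty(r)&=\log J_{-\infty}(Tr)-\log J_{-\infty}(1-r)\\ &=H_{-\infty}(Tr)-\sum_{i=0}^{a_1-1}H_{-\infty}(R^i(1-r)). \end{split} \]
Every argument on the right converges to an irrational. Finally, $h_p(r)=H_p(r)-H_{-p}(Tr)$ near $\alpha$.
\end{proof}

\section{A transfer function}\label{transfersection}

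Let $B(x)=\frac12\{x\}^2-\frac12\{x\}+\frac1{12}$, so that $B'=\psi$. Put $\eps_k=(-1)^k$, and for $0\le k\le n$ define
\[ \Phi_{k,n}(x)=\sum_{j=k}^{n-1}\eps_j\big(a_{j+1}B(q_jx)-\psi(q_jx)\psi(q_{j+1}x)\big), \qquad \Phi_n=\Phi_{0,n}. \]
Identity \eqref{dedekind} below is a form of the continued fraction formula for generalized Dedekind sums, cf.\ Knuth \cite{KN}.

\begin{lem}\label{transferlemma}
With universal implied constants, $|\Phi_n(x)-\Phi_n(x')|\ll1+q_n|x-x'|$, and
\[ S_N(\alpha,x)=\Phi_n(x+N\alpha)-\Phi_n(x)+O(1) \qquad\textrm{for } 0\le N\le q_n . \]
\end{lem}

\begin{proof}
We may assume $n\ge1$. Write $q=q_n$ and $r=p_n/q_n$. The function $\Phi_n$ is right-continuous and piecewise smooth. Off a finite subset of $\T$, its derivative telescopes:
\[ \Phi_n'(x)=-\sum_{j<n}\eps_j\big(q_{j-1}\psi(q_jx)+q_j\psi(q_{j+1}x)\big)=\eps_nq_{n-1}\psi(qx). \]

There is no jump at $0$. At $x\notin\Z$, no two consecutive numbers $q_jx$ are integers. If $q_jx\in\Z$ with $0<j<n$, the two terms containing $\psi(q_jx)$ add up to $-\eps_j\psi(q_jx)(\psi(q_{j+1}x)-\psi(q_{j-1}x))$. This is continuous at $x$, because the last factor is continuous and vanishes there. So jumps occur only at the points $mr$, $0<m<q$. As $p_nq_{n-1}\equiv\eps_{n-1}\pmod q$, the jump at $mr$ is
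\[ b_m=\eps_{n-1}\psi(q_{n-1}mr)=m/q-1/2 . \]
Put $b_0=b_q=0$. The $b_m$ sum to zero, so
\begin{equation}\label{dedekind}
\Phi_n(x)=\eps_n\frac{q_{n-1}}{q}B(qx)-\sum_{m=0}^{q-1}b_m\psi(x-mr)+\mathrm{const},
\end{equation}
where the sum is a step function. This gives the first claim.

Summation by parts in \eqref{dedekind} and the identity in \eqref{koksma} yield
\[ \Phi_n(x+r)-\Phi_n(x)=\frac{\psi(x)+\psi(x+r)}{2}-\frac{\psi(qx)}{q}. \]
Summing along the orbit proves the second claim with $r$ in place of $\alpha$. Since $|N\alpha-Nr|\le1/q$, the first claim and \eqref{koksma} allow us to return to $\alpha$.
\end{proof}

Let $\eta$ be a finite signed measure on $\T$. From now on, implied constants may depend on $p$ and on a bound for the total variation of $\eta$. Write $e(x)=e^{2\pi ix}$ and $\hat\eta(m)=\int e(-my)\dd\eta(y)$. Put $\Phi^\eta_{k,n}=\Phi_{k,n}*\eta$ and
\begin{equation}\label{Gq}
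G_q(u)=\int B(u-qy)\dd\eta(y)=\sum_{m\ne0}\frac{\hat\eta(mq)}{4\pi^2m^2}e(mu).
\end{equation}
The functions $G_q$ are uniformly bounded and uniformly Lipschitz.

For a bounded real function $\Phi$ on a torus, let $\Lambda_p(\Phi)=\frac1p\log\int e^{p\Phi}$, $\Lambda_\infty(\Phi)=\sup\Phi$ and $\Lambda_{-\infty}(\Phi)=\inf\Phi$. Each $\Lambda_p$ is $1$-Lipschitz in the supremum norm. The points $N\alpha$, $0\le N<q_n$, lie within $1/q_n$ of $q_n$ equally spaced points. So by Lemma \ref{transferlemma}, uniformly in $x$,
\begin{equation}\label{sampling}
\frac1p\log\Bigg(\frac1{q_n}\sum_{N<q_n}e^{p\Phi_n^\eta(x+N\alpha)}\Bigg)=\Lambda_p(\Phi_n^\eta)+O(1),
\end{equation}
with a maximum or minimum on the left if $p=\pm\infty$.

\begin{lem}\label{additivelemma}
For $0<p\le\infty$, let
\[ \mathcal R_{k,n}=\Lambda_p(\Phi^\eta_{k,n})-\sum_{k\le j<n}a_{j+1}\max(\eps_jG_{q_j}). \]
Then $\mathcal R_{0,n}=\mathcal R_{0,k}+\mathcal R_{k,n}+O(1)$ and $|\mathcal R_{k,n}|\ll\sum_{k\le j<n}\log(2a_{j+1})$.
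\end{lem}

\begin{proof}
Applying Lemma \ref{transferlemma} with both $k$ and $n$ shows that $\Phi^\eta_{k,n}(x+N\alpha)=\Phi^\eta_{k,n}(x)+O(1)$ for $0\le N<q_k$. By translation invariance,
\[ \int e^{p\Phi_n^\eta}=e^{O(1)}\int e^{p\Phi^\eta_{k,n}(x)}\frac1{q_k}\sum_{N<q_k}e^{p\Phi_k^\eta(x+N\alpha)}\dd x , \]
and \eqref{sampling} gives the first claim. For $p=\infty$, replace averages by suprema.

Next, $\Phi^\eta_{j,j+1}(x)=\eps_ja_{j+1}G_{q_j}(q_jx)+O(1)$. This is within $O(1)$ of its supremum on a set of measure at least $1/a_{j+1}$. Hence $|\mathcal R_{j,j+1}|\ll\log(2a_{j+1})$, and the second claim follows from the first.
\end{proof}

Let $v_k=(q_k,q_{k-1})$. For a finite, possibly empty word $c=(c_1,\ldots,c_L)$ of positive integers, let $\one_c(k)$ be the indicator of $(a_{k+1},\ldots,a_{k+L})=c$. For $z=(z_0,z_{-1})\in\T^2$, define $z_{j+1}=c_{j+1}z_j+z_{j-1}$ and
\[ \Psi_c(z)=\sum_{j=0}^{L-1}\eps_j\big(c_{j+1}B(z_j)-\psi(z_j)\psi(z_{j+1})\big). \]
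Then $\Phi_{k,k+L}(x)=\eps_k\Psi_c(xv_k)$ whenever $\one_c(k)=1$.

\begin{lem}\label{smoothinglemma}
There is a real trigonometric polynomial $P_c$ on $\T^2$ with $\sup|\Psi_c-P_c|\ll1$. The implied constant is universal; in particular, it does not depend on $L$.
\end{lem}

\begin{proof}
By a partition of unity and the Weierstrass theorem, it suffices to show that every point has a neighborhood on which $\osc\Psi_c\ll1$. At a point $z\ne0$, no two consecutive $z_j$ vanish. As in Lemma \ref{transferlemma}, a vanishing $z_j$ with $0<j<L$ causes no discontinuity, and $z_0,z_L$ affect one bounded term each.

Near $0$, lift the $z_j$ to small real numbers. The products $z_jz_{j+1}=c_{j+1}z_j^2+z_{j-1}z_j$ are nondecreasing in $j$, and for $z\ne0$ at most two of them vanish. For all other $j$ we have $\psi(z_j)\psi(z_{j+1})=\frac14\sgn(z_jz_{j+1})+o(1)$ as $z\to0$. The sign changes at most once, so the alternating sum of these terms is $O(1)$. This also holds at $z=0$.
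\end{proof}

\section{Proof of the limit laws}\label{proofsection}

Unless indicated otherwise, probabilities and expectations refer to Lebesgue measure. For random variables, $o(\cdot)$ is meant in measure; such estimates also hold under $\mu$. Put
\[ \ell=\log M, \qquad K=\min\{k:q_k>M\}, \qquad s_k=q_{k-1}/q_k . \]
Let $\F_k$ be the $\sigma$-algebra generated by $a_1,\ldots,a_k$, so that $\{k<K\}\in\F_k$.

We use standard facts from \cite{IK}. The atoms of $\F_k$ are intervals of length $q_k^{-2}(1+s_k)^{-1}$. Given $\F_k$, the variable $T^k\alpha$ has density $(1+s_k)(1+s_kx)^{-2}$. Thus
\begin{equation}\label{conditional}
\Pr(1/T^k\alpha\ge t\mid\F_k)=\frac{1+s_k}{t+s_k}, \qquad t\ge1 .
\end{equation}
Since $q_{k+2}\ge2q_k$, we always have $K\ll\ell$, and an interval $[Q,Q\ell^{O(1)}]$ contains $O(\log\ell)$ of the $q_k$. By L\'evy's theorem, $K/\ell\to12\log2/\pi^2$ almost everywhere. Finally, $K=k+1$ forces $a_{k+1}>M/(2q_k)$. So for $t\ge2$,
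\[ \Pr(a_K>t)\ll\E\sum_{k<K}\min(1/t,q_k/M)\ll\frac{\log t}{t}, \]
and in particular $a_K=o(\ell)$.

\subsection{Two laws of large numbers}

The first law is quantitative and allows arbitrary weights. It uses the classical second moment method of metric Diophantine approximation, cf.\ \cite{SC,BFH}.

\begin{lem}\label{variancelemma}
For any $w:\{\pm1\}\times\mathbb N\to[-1,1]$,
\[ \E\Bigg|\sum_{k<K}(1+s_k)w(\eps_k,q_k)-\sum_{q\le M}\frac{\varphi(q)}{q^2}\big(w(1,q)+w(-1,q)\big)\Bigg|^2\ll\ell\log\ell . \]
\end{lem}

\begin{proof}
The event $|\alpha-p_k/q_k|<1/(2q_k^2)$ is the event $1/T^k\alpha>2-s_k$. By \eqref{conditional}, its indicator $I_k$ satisfies $\E(I_k\mid\F_k)=(1+s_k)/2$. For $n>k$, $I_k$ is constant on all but at most one of the atoms of $\F_n$ inside a given atom of $\F_k$. That atom has relative measure $O(2^{k-n})$. Therefore the variables
\[ \zeta_k=\one_{\{k<K\}}w(\eps_k,q_k)(2I_k-1-s_k), \]
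which satisfy $\E(\zeta_k\mid\F_k)=0$, have $|\E\zeta_k\zeta_n|\ll2^{k-n}$. So $\E(\sum_k\zeta_k)^2\ll\ell$, and we may replace $1+s_k$ by $2I_k$.

Let $E_q^\eps$ be the set of $\alpha$ such that $0<\eps(\alpha-a/q)<1/(2q^2)$ for some $a$ coprime to $q$. It has measure $\varphi(q)/(2q^2)$. By Legendre's theorem,
\[ \sum_{k<K}I_kw(\eps_k,q_k)=\sum_{q\le M}\sum_{\eps=\pm1}w(\eps,q)\one_{E_q^\eps}. \]
It remains to bound the variance of this sum. Consider pairs of denominators $q\le r\le M$. Those with $q>r/\ell^9$ contribute $O(\ell\log\ell)$. Indeed, each $\alpha$ has only that many such pairs of convergent denominators, and $\sum1/(qr)$ over these pairs obeys the same bound.

For the other pairs, let $\boldsymbol\mu$ be the M\"obius function, $\tau$ the divisor function, and $C_q$ the arc between $0$ and $\eps/(2q^2)$. Then
\[ \one_{E_q^\eps}(\alpha)=\sum_{d\mid q}\boldsymbol\mu(q/d)\sum_{a\bmod d}\one_{C_q}(\alpha-a/d). \]
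The differences $b/d'-a/d$ cover each multiple of $1/\mathrm{lcm}(d,d')$ in $\T$ exactly $\gcd(d,d')$ times. Hence
\[ \sum_{a,b}\int\one_{C_q}(\alpha-a/d)\one_{C_r}(\alpha-b/d')\dd\alpha=dd'|C_q||C_r|+O\big(\gcd(d,d')/r^2\big). \]
So each covariance is $O(\tau(q)\tau(r)\gcd(q,r)/r^2)$. Using $\gcd(q,r)\le\sum_{d\mid q,\,d\mid r}d$, their sum is
\[ \ll\sum_{r\le M}\frac{\tau(r)}{r^2}\sum_{d\mid r}d\,\tau(d)\sum_{j\le r/(d\ell^9)}\tau(j)\ll\ell^{-8}\sum_{r\le M}\frac{\tau(r)^3}{r}\ll1 . \qedhere \]
\end{proof}

The second law is qualitative. It concerns arrays $X=(X_k)$ of random variables, which may depend on $M$. A \emph{monomial} is an array
\[ X_k=\eps_k^j\,g(s_k)\,\one_c(k)\,e\big((\xi+M\alpha h)\cdot v_k\big) \]
with fixed $j\in\{0,1\}$, $g\in C^1[0,1]$, word $c$, $\xi\in\R^2$ and $h\in\Z^2$. It is \emph{rational} if $h=0$ and $\xi\in\Q^2$. An array is \emph{regular} if it is a limit of linear combinations of monomials in the seminorm
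\[ \|X\|=\limsup_{M\to\infty}\ \ell^{-1}\,\E\sum_{k<K}|X_k| . \]
A regular array is \emph{even} if monomials with $j=0$ suffice.

Linear combinations of monomials are bounded, and they form an algebra closed under conjugation. By the Weierstrass theorem, a Lipschitz function of finitely many regular arrays is therefore regular. So is a product of bounded regular arrays. The same holds for even arrays.

\begin{lem}\label{regularlemma}
If $X$ is regular, then $\ell^{-1}\sum_{k<K}X_k$ converges in $L^1$ to a constant $\mathfrak m(X)$. We have $\mathfrak m(X)=0$ for nonrational monomials, and $\mathfrak m((\eps_kX_k))=0$ for even $X$.
\end{lem}

\begin{proof}
It suffices to treat monomials.

\emph{Rational monomials.} Choose $m\ge3$ with $m\xi\in\Z^2$. Let $\mathcal G$ be the group of $2\times2$ matrices modulo $m$ with determinant $\pm1$. Jager and Liardet \cite{JL} (see also \cite[Section 1]{BO2}) proved that the map
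\[ (x,P)\mapsto\left(Tx,\ P\begin{pmatrix}0&1\\1&\lfloor1/x\rfloor\end{pmatrix}\right) \]
on $[0,1]\times\mathcal G$ is ergodic for the product of the Gauss measure and the uniform measure. The $k$th iterate of $(\alpha,\mathrm{Id})$ is $(T^k\alpha,P_k)$, where $P_k$ has bottom row $(q_{k-1},q_k)$ and determinant $\eps_k$.

Up to an error $O(2^{-n})$, $s_k$ is a function of $a_{k-n+1},\ldots,a_k$. Hence, up to the same error, $X_k$ is a fixed bounded function of $(T^{k-n}\alpha,P_{k-n})$. The theorems of Birkhoff and L\'evy give the convergence, on letting $n\to\infty$. If $j=1$, negating the top row of $P$ negates this function, so its mean is zero.

\emph{Nonrational monomials, first moment.} We claim that
\begin{equation}\label{firstmoment}
\E\sum_{k<K}X_k=o(\ell).
\end{equation}
Apart from the cases $q_k=1$, the atoms of all the $\F_k$ correspond bijectively to pairs $(\eps_k,v_k)$. Here $\eps_k$ is any sign, and $v_k=v=(q,q')$ is any primitive vector with $0<q'<q$. On each atom, $\one_c(k)$ is the indicator of a subinterval.

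If $h\ne0$, the integral of $X_k$ over the atom is $\ll\min(q^{-2},(M|h\cdot v|)^{-1})$. For small $\delta>0$, the vectors with $|h\cdot v|\ge\delta q$ contribute $O(1/\delta)$ in total. For each $q$ there are $O(\delta q+1)$ other vectors, and these contribute $O(\delta\ell+1)$. This proves \eqref{firstmoment}.

If $h=0$, the integral is $\eps_k^jq^{-2}\gamma(q'/q)e(\xi\cdot v)$ with a fixed $\gamma\in C^1[0,1]$. For either sign, M\"obius inversion leads to the sum
\[ \sum_{d\ge1}\frac{\boldsymbol\mu(d)}{d^2}\sum_{0<q'<q\le M/d}\frac{\gamma(q'/q)}{q^2}e(d\xi\cdot v). \]
The inner sum is $O(\ell)$ uniformly in $d$. It is also $O_d(1)$, because $d\xi\notin\Z^2$ and shifting $v$ by a unit vector changes the weights by $O(1)$ in total. Again \eqref{firstmoment} follows.

\emph{Nonrational monomials, second moment.} We use van der Corput's method. Fix $n\ge1$ and a word $c'$ of length $n$. If $\one_{c'}(k)=1$, then $s_{k+n}$ is a fixed smooth function of $s_k$, and $v_{k+n}=Av_k$ with a fixed integer matrix $A$. This matrix has determinant $\pm1$ and an eigenvalue greater than $1$, so $A^\top-\mathrm{Id}$ is invertible over $\Q$. Hence $\one_{c'}(k)X_{k+n}\overline{X_k}$ is zero or a nonrational monomial.

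The words $c'$ with a letter greater than $Q$ contribute $O(n/Q)$ to the seminorm. So \eqref{firstmoment} gives $\E\sum_{k<K}X_{k+n}\overline{X_k}=o(\ell)$. For fixed $H$, the Cauchy--Schwarz inequality now yields
\[ \E\Big|\sum_{k<K}X_k\Big|^2\ll H^2+\ell\,\E\sum_{k<K}\Big|\frac1H\sum_{n<H}X_{k+n}\Big|^2\ll\frac{\ell^2}{H}+o(\ell^2). \]
Letting $H\to\infty$ completes the proof.
\end{proof}

\subsection{The remainder terms}

We now let
\begin{equation}\label{eta}
\eta=\eta'+\eta''*\delta_{-M\alpha}
\end{equation}
with fixed finite signed measures $\eta',\eta''$.

\begin{lem}\label{examplelemma}
The following arrays are regular and even:
\begin{enumerate}
\item[(i)] $\psi(q_kx)\psi(q_{k-1}x)$, where $x=y$ or $x=y+M\alpha$ with a fixed $y\in\R$;
\item[(ii)] $\hat\eta(n\cdot v_k)$, with a fixed $n\in\Z^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) If $x=y$ is rational, the array is a linear combination of monomials with $j=0$. Otherwise, by Lemma \ref{regularlemma} and Weyl's criterion, the measures $\ell^{-1}\E\sum_{k<K}\delta_{xv_k}$ converge weakly to a multiple of Haar measure on $\T^2$. It then suffices to approximate the Riemann integrable function $\psi(z_0)\psi(z_{-1})$ in $L^1(\T^2)$ by trigonometric polynomials.

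(ii) Since $e(M\alpha n\cdot v_k)$ is a monomial, we may assume that $\eta$ is fixed and $n\ne0$. The atomic part of $\eta$ gives a uniformly convergent series of monomials. The continuous part $\eta_c$ satisfies
\[ |\hat\eta_c(n\cdot v_k)|^2=\iint e\big((y-y')n\cdot v_k\big)\dd\eta_c(y)\dd\eta_c(y'). \]
For almost every pair $(y,y')$, the difference $y-y'$ is irrational, so the integrand is a nonrational monomial. Lemma \ref{regularlemma}, dominated convergence and the Cauchy--Schwarz inequality give $\|\hat\eta_c(n\cdot v_k)\|=0$.
\end{proof}

\begin{lem}\label{remainderlemma}
Let $\eta$ be as in \eqref{eta}, and $0<p\le\infty$. There is a constant $c_p$ such that
\begin{align}
\Phi_K^\eta(0)&=\sum_{k<K}a_{k+1}\eps_kG_{q_k}(0)+o(\ell),\label{point}\\
\Lambda_p(\Phi_K^\eta)&=\sum_{k<K}a_{k+1}\max(\eps_kG_{q_k})+c_p\ell+o(\ell),\label{upper}\\
\Lambda_{-p}(\Phi_K^\eta)&=\sum_{k<K}a_{k+1}\min(\eps_kG_{q_k})-c_p\ell+o(\ell).\label{lower}
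\end{align}
The constant $c_p$ is unchanged by translations of $\eta$.
\end{lem}

\begin{proof}
By Lemmas \ref{regularlemma} and \ref{examplelemma} (i), after shifting the index by one,
\[ \ell^{-1}\sum_{k<K}\eps_k\psi(q_kx)\psi(q_{k+1}x)\to0 \quad\textrm{in } L^1 \]
for $x=-y$ and for $x=M\alpha-y$. Integrating over $y$ and using dominated convergence proves \eqref{point}.

To prove \eqref{upper}, fix $L\ge1$. The implied constants below do not depend on $L$. By Lemma \ref{additivelemma},
\begin{equation}\label{blocks}
\sum_{k<K}\mathcal R_{k,k+L}=\sum_{j<L}(\mathcal R_{0,K+j}-\mathcal R_{0,j})+O(\ell)=L\mathcal R_{0,K}+O(\ell)+\zeta .
\end{equation}
Here $\E|\zeta|$ is bounded in terms of $L$, by \eqref{conditional} and because $K$ is a stopping time. The same lemma lets us choose a finite set $\mathcal C$ of words of length $L$ such that
\[ \Big\|\mathcal R_{k,k+L}\Big(1-\sum_{c\in\mathcal C}\one_c(k)\Big)\Big\|\le1 . \]

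Let $c\in\mathcal C$ and $\one_c(k)=1$. Lemma \ref{smoothinglemma} gives $\Phi^\eta_{k,k+L}(x)=\eps_kQ_{c,k}(xv_k)+O(1)$, where
\[ Q_{c,k}(z)=\sum_{n\in\Z^2}\hat P_c(n)\hat\eta(n\cdot v_k)e(n\cdot z). \]
The Lipschitz constant of $Q_{c,k}$ is bounded in terms of $c$. Since $v_k$ is primitive, every point of $\T^2$ lies within $1/q_k$ of the subgroup $\{xv_k:x\in\T\}$. Comparing its cosets, we get $\Lambda_p(\Phi^\eta_{k,k+L})=\Lambda_p(\eps_kQ_{c,k})+O(1)$ for $k\ge k_0(\mathcal C)$. Also, $q_{k+j}=n_{c,j}\cdot v_k$ with fixed $n_{c,j}\in\Z^2$.

For $\eps=\pm1$, define
\[ X_k^\eps=\sum_{c\in\mathcal C}\one_c(k)\Bigg(\Lambda_p(\eps Q_{c,k})-\sum_{j<L}c_{j+1}\max\big(\eps\eps_jG_{n_{c,j}\cdot v_k}\big)\Bigg). \]
By \eqref{Gq}, each bracket is a uniform limit of Lipschitz functions of finitely many arrays $\hat\eta(n\cdot v_k)$. So $X^{1}$ and $X^{-1}$ are regular and even. The array $(X_k^{\eps_k})$ is then regular with mean $m_L=\frac12(\mathfrak m(X^1)+\mathfrak m(X^{-1}))$.

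We have shown that $\|\mathcal R_{k,k+L}-X_k^{\eps_k}\|\ll1$. Together with \eqref{blocks}, this gives
\[ \limsup_{M\to\infty}\E\left|\frac{\mathcal R_{0,K}}{\ell}-\frac{m_L}{L}\right|\ll\frac1L . \]
Hence $m_L/L$ is a Cauchy sequence, and its limit $c_p$ satisfies \eqref{upper}. Replacing $\eta$ by $-\eta$ interchanges $X^1$ and $X^{-1}$, which proves \eqref{lower}. Translating $\eta$ does not change $\mathcal R_{0,K}$.
\end{proof}

\subsection{Decoupling the phases}

For each $M$, let $W_k:\T\to\R$ be $\F_k$-measurable random functions which vanish for $k\ge K$. Assume that their supremum norms and Lipschitz constants are bounded by a fixed constant, on which implied constants may depend. Define
\[ Z_k(u)=\exp\big(ia_{k+1}W_k(u)/\ell\big), \qquad \phi_k=\E\Big(\int_0^1Z_k(u)\dd u\ \Big|\ \F_k\Big). \]

Let $\theta(s)=\sum_{n\ge1}\frac{s}{n(n+s)}$. Summation by parts in \eqref{conditional}, followed by comparison with $\sum_ne^{itn}/n=-\log(1-e^{it})$, gives for $0<|t|\le1$
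\[ \begin{split} \E(e^{ita_{k+1}}\mid\F_k)&=1+(1-e^{-it})\sum_{n\ge1}\frac{1+s_k}{n+s_k}e^{itn}\\ &=1-(1+s_k)\Big(\frac\pi2\chi(t)+it\theta(s_k)\Big)+O(|t|^{3/2}). \end{split} \]
Consequently, for $k<K$,
\begin{equation}\label{logphi}
\log\phi_k=-\frac{1+s_k}{\ell}\int_0^1\Big(\frac\pi2\chi(W_k)+iW_k\big(\theta(s_k)-\log\ell\big)\Big)\dd u+O(\ell^{-3/2}).
\end{equation}
In particular $|\phi_k|=1+O(1/\ell)$, so all subproducts of $\prod_k\phi_k^{-1}$ are uniformly bounded.

Dividing by conditional characteristic functions is a standard device for dependent sums \cite{JA}. The point of the next lemma is that it works even though $Mq_k\alpha$ is not $\F_{k+1}$-measurable.

\begin{lem}\label{decouplinglemma}
We have $\int\prod_{k}\big(Z_k(Mq_k\alpha)/\phi_k\big)\dd\mu(\alpha)\to1$ as $M\to\infty$.
\end{lem}

\begin{proof}
First let $\mu$ be Lebesgue measure. Put
\[ X_k=Z_k(Mq_k\alpha)/\phi_k, \qquad V_k=\phi_k^{-1}\int_0^1Z_k(u)\dd u, \qquad \rho_k=\min(1,a_{k+1}/\ell). \]
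Then $V_k$ is $\F_{k+1}$-measurable and $\E(V_k\mid\F_k)=1$, so $\E\prod_kV_k=1$. Moreover,
\begin{equation}\label{small}
\E(\rho_k\mid\F_k)+\E(|V_k-1|\mid\F_k)\ll\frac{\log\ell}{\ell}.
\end{equation}
We exchange the factors one at a time:
\[ \prod_kX_k-\prod_kV_k=\sum_{j<K}\Xi_j\prod_{n>j}V_n, \qquad \Xi_j=(X_j-V_j)\prod_{k<j}X_k . \]
Note that $|\Xi_j|\ll\rho_j$. Call an atom of $\F_{j+1}$ \emph{good} if $q_j\le M/\ell^5$ and $a_{j+1}\le\ell^2$ on it. By \eqref{conditional} and \eqref{small}, all other atoms contribute $O((\log\ell)^2/\ell)$ in total to the expectation of the sum.

Fix $j$ and a good atom $I$, and write $\omega=Mq_j$. On $I$, the factor $X_j-V_j$ is a function of $\alpha$ with period $1/\omega$, mean zero, size $O(\rho_j)$ and Lipschitz constant $O(\rho_j\ell\omega)$. The product $\prod_{k<j}X_k$ is bounded, and its Lipschitz constant on $I$ is
\[ \ll\frac M\ell\sum_{k<j}a_{k+1}q_k\ll\frac\omega\ell . \]
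For $n>j$, let $\Gamma_n=\E(\Xi_j\mid\F_n)$. The atoms of $\F_n$ have length $\asymp q_n^{-2}$. Integration by parts resp.\ the Lipschitz bounds give, on $I$,
\begin{equation}\label{Gamma}
|\Gamma_n|\ll\rho_j\Big(\frac{q_n^2}{\omega}+\frac1\ell\Big), \qquad |\Gamma_{n+1}-\Gamma_n|\ll\rho_j\min\Big(1,\frac{\ell\omega}{q_n^2}\Big).
\end{equation}
Expanding $\prod_{n>j}V_n$ into martingale differences yields
\[ \E\Big(\Xi_j\prod_{n>j}V_n\ \Big|\ I\Big)=\Gamma_{j+1}+\sum_{n>j}\E\Big((\Gamma_{n+1}-\Gamma_n)(V_n-1)\prod_{j<k<n}V_k\ \Big|\ I\Big). \]
Since $I$ is good, $q_{j+1}^2\ll\omega/\ell$, so $|\Gamma_{j+1}|\ll\rho_j/\ell$. The sum has $O(\ell)$ nonzero terms. We split each according to the size of $q_n$, which is $\F_n$-measurable, and use \eqref{small}.
\begin{itemize}
\item If $q_n^2\le\omega/\ell^5$ and $a_{n+1}\le\ell^2$, or if $q_n^2\ge\omega\ell^2$, then $|\Gamma_{n+1}-\Gamma_n|\ll\rho_j/\ell$ by \eqref{Gamma}. These cases contribute $O(\rho_j(\log\ell)/\ell)$.
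\item The events $a_{n+1}>\ell^2$ have conditional probability $O(\ell^{-2})$, and contribute $O(\rho_j/\ell)$.
\item For each $\alpha$, only $O(\log\ell)$ indices satisfy $\omega/\ell^5<q_n^2<\omega\ell^2$. These contribute $O(\rho_j(\log\ell)^2/\ell)$.
\end{itemize}
Since $\E\sum_{j<K}\rho_j\ll\log\ell$, we conclude that $\E\prod_kX_k=1+O((\log\ell)^3/\ell)$.

Now fix $k_0$ and an atom $I_0$ of $\F_{k_0}$, and apply this result to the functions $W_k\one_{I_0}\one_{\{k\ge k_0\}}$. Off $I_0$ all factors equal $1$, and on $I_0$ the first $k_0$ omitted factors tend to $1$ pointwise. Hence $\int_{I_0}(\prod_kX_k-1)\dd\alpha\to0$. The products are uniformly bounded, and the indicators of such atoms span a dense subspace of $L^1$. The claim follows for every $\mu$.
\end{proof}

\subsection{Functions of bounded variation}

We shall use $\sum_{q\le M}\varphi(q)/q^2=\frac6{\pi^2}\ell+O(1)$. Also, for any bounded sequence $b$,
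\begin{equation}\label{totient}
\sum_{q\le M}\frac{\varphi(q)}{q^2}\sum_{m\ge1}\frac{b(mq)}{m^2}=\sum_{n\le M}\frac{b(n)}{n}+O(1).
\end{equation}
Indeed, $\sum_{q\mid n}\varphi(q)=n$, and the terms with $mq>M$ contribute $O(1)$.

\begin{proof}[Proof of Theorem \ref{maintheorem}]
Changing $f$ at countably many points affects only countably many $\alpha$. So we may assume that $f$ is right-continuous. Then $f=\psi*\eta$ with the fixed measure $\eta=-\mathrm{d}f$. By \eqref{koksma}, $F_q=G_q-G_q(0)$.

(i) The closure $\mathcal K$ of $\{F_q\}$ in $C(\T)$ is compact. Its elements vanish at $0$, so they are separated by their Fourier coefficients of nonzero index. By \eqref{Gq}, Lemma \ref{examplelemma} and the Stone--Weierstrass theorem, $g(F_{q_k})$ is regular and even for every $g\in C(\mathcal K)$. Applying both Lemma \ref{variancelemma} and Lemma \ref{regularlemma} to $(1+s_k)g(F_{q_k})$ shows that $\ell^{-1}\sum_{q\le M}\varphi(q)q^{-2}g(F_q)$ converges. This proves the existence of $F$.

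Next, take $b=|\hat\eta|^2$ in \eqref{totient}. By Wiener's lemma, the averages of $b$ tend to $\sum_y\eta(\{y\})^2$. In view of \eqref{Gq}, we obtain
\[ \frac6{\pi^2}(2\pi)^4\,\E\sum_{m\ge1}m^2|\hat F(m)|^2=\sum_y\eta(\{y\})^2 . \]
Thus $F=0$ almost surely if and only if $\eta$ has no atoms.

(ii) By Lemma \ref{transferlemma}, $S_M^f=\Phi_K^\eta(M\alpha)-\Phi_K^\eta(0)+O(1)$. The quantity $L_{p,M}$ lies between $L_{p,q_{K-1}}$ and $L_{p,q_K}$. So Lemma \ref{transferlemma} and \eqref{sampling} give, for every $p\ne0$,
\[ L_{p,M}=\Lambda_p(\Phi_K^\eta)-\Phi_K^\eta(0)+\ell/p+O(a_K), \]
where $1/p=0$ for $p=\pm\infty$. Fix $t\in\R^3$, and for $k<K$ put
\[ W_k(u)=t_1\eps_kF_{q_k}(u)+t_2\max(\eps_kF_{q_k})+t_3\min(\eps_kF_{q_k}). \]
Apply Lemma \ref{remainderlemma} to $\eta$, and \eqref{point} also to $\eta*\delta_{-M\alpha}$. With $c_{-p}=-c_p$, this gives
\begin{equation}\label{reduction}
\begin{split} t\cdot(S_M^f,L_{p,M},L_{p',M})={}&\sum_{k<K}a_{k+1}W_k(Mq_k\alpha)\\ &+\big(t_2(c_p+1/p)+t_3(c_{p'}+1/p')\big)\ell+o(\ell). \end{split}
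\end{equation}

We now sum \eqref{logphi} over $k$. By Lemma \ref{variancelemma} and (i),
\[ \frac1\ell\sum_{k<K}(1+s_k)\int_0^1\chi(W_k)\dd u=\frac{12}{\pi^2}\E\chi(t\cdot Y)+o(1). \]
Further, $\int_0^1W_k\dd u=\frac12(t_2-t_3)\osc F_{q_k}+\eps_kg(F_{q_k})$ with some $g\in C(\mathcal K)$. So Lemma \ref{variancelemma} resp.\ Lemma \ref{regularlemma} gives
\begin{align*}
\sum_{k<K}(1+s_k)\int_0^1W_k\dd u&=(t_2-t_3)A_M+o(\ell/\log\ell),\\
\sum_{k<K}(1+s_k)\theta(s_k)\int_0^1W_k\dd u&=(t_2-t_3)\kappa\ell+o(\ell),
\end{align*}
where $\kappa=\frac12\mathfrak m\big((1+s_k)\theta(s_k)\osc F_{q_k}\big)$. This constant is unchanged by translations of $f$. Altogether,
\[ \prod_k\phi_k=\exp\left(-\frac6\pi\E\chi(t\cdot Y)+i(t_2-t_3)\Big(\frac{A_M\log\ell}{\ell}-\kappa\Big)\right)+o(1). \]
The main term is deterministic. By Lemma \ref{decouplinglemma} and bounded convergence, $\int\prod_kZ_k(Mq_k\alpha)\dd\mu$ has the same asymptotics. Together with \eqref{reduction}, this proves the theorem with $d_p=c_p+1/p-\sgn(p)\kappa$.
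\end{proof}

In the remaining proofs we use $\chi(bt)=b\chi(t)+\frac{2i}{\pi}tb\log b$ for $b>0$. The last term only shifts the centering.

\begin{proof}[Proof of Theorems \ref{betatheorem} and \ref{kestentheorem}]
Apply Theorem \ref{maintheorem} to $f(\cdot+\beta)$. Since $\eps F(U)$ is symmetric, the first coordinate of the limit is Cauchy with scale $\sigma=\frac6\pi\E|F(U)|$. Part (i) decides when $\sigma>0$.

For $f=\psi$ we have $F_q(u)=B(u+q\beta)-B(q\beta)$. Under the weights $\varphi(q)/q^2$, the limit law of $\{q\beta\}$ is that of $X_\beta$. For irrational $\beta$ this follows from Lemmas \ref{variancelemma} and \ref{regularlemma}. For rational $\beta$ it is the equidistribution of primitive vectors $(q,q')$ among the residue classes modulo $m$ with $\gcd(q,q',m)=1$. Hence $F(u)=B(u+X_\beta)-B(X_\beta)$.

As $B(x)=\frac18(2\{x\}-1)^2-\frac1{24}$, the formula for $\sigma$ follows. We also get $\max F=(1-\Theta)/8$, $\min F=-\Theta/8$ and $A_M=\frac3{4\pi^2}\ell+O(1)$. Rescaling gives the characteristic function in Theorem \ref{betatheorem}, with a centering constant independent of $\beta$. The case $\beta=0$ identifies this constant as $D_\infty$.

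If $2\beta\in\Z$, then $\Theta\in\{0,1\}$, and the characteristic function is $e^{-\chi(t_1)-\chi(-t_2)}$. Otherwise its modulus at $(1,1)$ is $\exp(-2\E|2\Theta-1|)>e^{-2}$, whereas independence would give $e^{-2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intervalcorollary}]
Here $F_q'=\one_{[0,\{qr\})}-\{qr\}$ almost everywhere on $[0,1)$. So $\min F_q=0$ and
\[ \max F_q=\{qr\}(1-\{qr\})=\frac16-2B(qr). \]
By \eqref{totient} with $b(n)=\cos(2\pi nr)$, we have $A_M=\ell/\pi^2+O_r(1)$. In particular, $\E\max F=1/6$. The last two coordinates of $Y$ are $(\max F,0)$ or $(0,-\max F)$, each with probability $1/2$. The claim follows from Theorem \ref{maintheorem}.
\end{proof}

\subsection{The discrepancy}

\begin{proof}[Proof of Theorem \ref{discrepancytheorem}]
Let $W\ge0$ be a fixed Lipschitz function on $\T$ with mean $w>0$. Take $W_k=tW$ for $k<K$ in Lemma \ref{decouplinglemma}, and sum \eqref{logphi} as before. For some constant $c_W$ we obtain
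\begin{equation}\label{Wlaw}
\frac{\sum_{k<K}a_{k+1}W(Mq_k\alpha)-\frac{12w}{\pi^2}\ell\log\ell-c_W\ell}{\frac{6w}{\pi}\ell}\tod\Stab(1,1).
\end{equation}

Since $\one_{[a,b)}(\{x\})-(b-a)=\psi(x-b)-\psi(x-a)$, we have $\Disc_N(\alpha)=\osc S_N(\alpha,\cdot)$. By Lemma \ref{transferlemma}, $\Disc_M(\alpha)=\osc\Phi_K^\eta+O(1)$ with $\eta=\delta_{-M\alpha}-\delta_0$. For this measure $G_q(u)=B(u+Mq\alpha)-B(u)$. Its oscillation is $W(Mq\alpha)$, where $W(x)=\{x\}(1-\{x\})$. So Lemma \ref{remainderlemma} gives
\[ \Disc_M(\alpha)=\sum_{k<K}a_{k+1}W(Mq_k\alpha)+2c_\infty\ell+o(\ell). \]
The first claim is \eqref{Wlaw} with $w=1/6$.

For the second claim we show that
\begin{equation}\label{maxdisc}
\max_{0\le N<q_n}\Disc_N(\alpha)=2\osc\Phi_n+O(1);
\end{equation}
compare Schoissengeier's explicit formulas for the discrepancy \cite{SCH2}. The upper bound is immediate from Lemma \ref{transferlemma}. For the lower bound, choose $x,x'$ with $\Phi_n(x')-\Phi_n(x)\ge\osc\Phi_n-1$. Choose $N<q_n$ such that $x+N\alpha$ is within $O(1/q_n)$ of $x'$ in $\T$. The function $\Phi_n$ is even off a finite set, so $\Phi_n(-y)=\Phi_n(y)+O(1)$ everywhere. Hence
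\[ S_N(\alpha,x)=\osc\Phi_n+O(1), \qquad S_N(\alpha,-x')=-\osc\Phi_n+O(1), \]
which proves \eqref{maxdisc}.

Use \eqref{maxdisc} with $n=K-1$ and $n=K$, and Lemma \ref{remainderlemma} with $\eta=\delta_0$. Since $\osc B=1/8$,
\[ \max_{0\le N<M}\Disc_N(\alpha)=\frac14\sum_{k<K}a_{k+1}+\mathrm{const}\cdot\ell+o(\ell). \]
The second claim is \eqref{Wlaw} with $W=1/4$.
\end{proof}

\end{document}
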